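# Counterexamples to the Lawson–Simons conjecture for pointwise pinching and for harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct pointwise strictly 1/4-pinched metrics on $S^9$ and $S^{11}$ that contain closed, embedded, strictly stable minimal submanifolds of dimensions 5 and 6. Every odd-dimensional sphere of dimension at least 3 has metrics with pointwise pinching arbitrarily close to 1 and a strictly stable closed geodesic. This disproves the Lawson–Simons conjecture in its pointwise formulation. We also disprove the harmonic map version of the conjecture, even under the global bounds $1/4<K\le1$.

## 1. Introduction

All manifolds and metrics are smooth, and $g_0$ is the unit round metric. A metric with positive sectional curvature $K$ is

- *pointwise $\delta$-pinched* if $\min K>\delta\max K$ at each point;
- *globally $\delta$-pinched* if $\delta<K\le1$ everywhere, after scaling.

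A minimal submanifold or harmonic map is *stable* if its second variation is nonnegative, and *strictly stable* if it is positive definite. Following [LS], an integral cycle is *stable* if its mass has a local minimum at time zero along the flow of every smooth vector field.

### The problem and previous results

Simons [Si] and Lawson–Simons [LS] proved that the round $S^n$ has no stable minimal submanifolds or currents of dimension $0<k<n$. The following conjecture goes back to [LS, p. 438].

**Lawson–Simons conjecture.** A closed simply connected 1/4-pinched $n$-manifold contains no closed stable minimal submanifold of dimension $0<k<n$.

Two formulations are in use. Franz–Trinca [FT] and Han–Wen [HW] state it with pointwise pinching, which is the hypothesis of the Brendle–Schoen sphere theorem [BS]. Chen [Ch] states it with global pinching.

The conjecture is known in the following cases:

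- minimal two-spheres (Aminov [Am]; see also Micallef–Moore [MM]);
- metrics $C^2$-close to $g_0$ (Howard–Wei [HoW]);
- global pinching above a constant $\delta(n,k)<1$ (Howard [Ho]);
- Euclidean hypersurfaces (Shen–Xu [SX]);
- conformally round spheres, when $2\le k\le n-2$ ([FT], [Ch]).

Shen and Xu also claimed the case of 0.77-pinching, but [FT] reports a step that could not be verified.

In the other direction, the best examples on spheres that I know of are Berger spheres. Ziller found stable closed geodesics in them for pinching up to $1/5$ (see [FT, §1.2]). By Torralbo–Urbano [TU], their stable $k$-dimensional submanifolds require pinching at most $1/(4k+1)$.

The **harmonic version** of the conjecture asserts that every stable harmonic map from a closed manifold into a closed simply connected 1/4-pinched manifold of dimension $n\ge3$ is constant (see [Ho], [Ok], [HW]). Leung [Le] proved this for round spheres. Howard [Ho] proved it under global $\delta(n)$-pinching, and Okayasu [Ok] under global 0.83-pinching.

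### New results

Let
$$\Sigma_m=\{e^{i\theta}p:\ \theta\in\mathbb R,\ p\in S^m\subset\mathbb R^{m+1}\}\subset S^{2m+1}\subset\mathbb C^{m+1}.$$
This is an embedded copy of $(S^1\times S^m)/\pm1$. It is orientable when $m$ is odd.

**Theorem A.** For every $\delta<3/11$, there is a pointwise $\delta$-pinched metric on $S^9$ in which $\Sigma_4$ is a strictly stable minimal submanifold. For every $\delta<9/35$, the same holds for $\Sigma_5\cong S^1\times S^5$ in $S^{11}$.

Both constants exceed $1/4$. For curves, no pointwise pinching constant suffices.

**Theorem B.** Let $n\ge3$ and $\delta<1$. There is a pointwise $\delta$-pinched metric on $S^n$ with a nonzero stable integral 1-cycle. If $n$ is odd, the cycle is a strictly stable embedded closed geodesic.

For harmonic maps we obtain globally pinched examples.

**Theorem C.** Let $n\ge3$.

1. Let $\delta<1/(n-1)$ and $\delta'<1$. There are metrics $g,h$ on $S^n$ such that $\mathrm{id}:(S^n,h)\to(S^n,g)$ is a strictly stable harmonic map, $\delta<K_g\le1$, and $g$ is pointwise $\delta'$-pinched. The metric $g$ can be taken arbitrarily $C^1$-close to $g_0$.
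2. Let $\delta>1/(n-1)$. If $g$ is sufficiently $C^1$-close to $g_0$ and $K_g\ge\delta$, then every stable harmonic map from a closed connected manifold into $(S^n,g)$ is constant.

**Theorem D.** For $n=3,4$, there is a metric on $S^n$ with $1/4<K\le1$ that receives a nonconstant stable harmonic map from a closed Riemann surface of genus $2n^2-1$.

Theorems A and B disprove the conjecture as stated in [FT] and [HW]. Theorems C and D disprove the harmonic version under either definition of pinching. In particular, the best dimension-independent global constant for harmonic maps lies between $1/2$ and Okayasu's $0.83$.

The theorems of Howard and Okayasu are sometimes quoted with the pointwise definition. Theorems B and C show that, for curves and for harmonic maps, the global hypothesis is essential.

This paper does not decide the globally pinched conjecture for minimal submanifolds. Nor does it decide the globally pinched harmonic version in the remaining dimensions $n\ge5$.

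### Method

Han, Jin and Wen [HJW] study stable Yang–Mills–Higgs pairs by summing the second variation over the conformal gradient fields of the sphere. The method originates in [Si], [LS] and [BL].

We use the same test in the opposite direction. We choose situations in which these fields are the lowest modes, so that passing the test implies stability. The second variation has one part determined by the 1-jet of the metric and one part determined by curvature. We keep the first part, and lower the curvature on a thin set.

The tool for lowering curvature, Lemma 2, is a quantitative instance of the local flexibility principle of Gromov and Bär–Hanke [BH]. The proof of Theorem C also uses the div–curl argument of Murat and Tartar. We give direct proofs of what we need from both.

## 2. Two tools

### Conformal fields

Let $D$ be the Levi-Civita connection of the unit sphere $S^m$. For $a\in\mathbb R^{m+1}$ put $V_a(p)=a-\langle a,p\rangle p$, and let $\mathcal V$ be the space of these fields. As in [HJW, Proposition 3.1],
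$$D_XV_a=-\langle a,p\rangle X,\qquad D^*DV_a=V_a.\tag{1}$$

**Lemma 1.** Let $m\ge3$. Every vector field $w$ on $S^m$ satisfies $\int|Dw|^2\ge\int|w|^2$. If $w$ is $L^2$-orthogonal to $\mathcal V$, then $\int|Dw|^2\ge(m-1)\int|w|^2$.

*Proof.* The operator $D^*D=\Delta_{\rm Hodge}-(m-1)$ preserves the splitting into gradients and divergence-free fields. On gradients of spherical harmonics of degree $l$, its eigenvalue is $l(l+m-1)-(m-1)$. This equals 1 for $l=1$, which gives $\mathcal V$, and is at least $m+3$ for $l\ge2$. If $\operatorname{div}w=0$, then
$$0\le\tfrac12\int|L_wg_0|^2=\int|Dw|^2-(m-1)|w|^2.\qquad\blacksquare$$

### Changing curvature along a submanifold

We identify an algebraic curvature tensor with its biquadratic form $R(X,Y)=\mathrm{Rm}(X,Y,Y,X)$. Put $R_1(X,Y)=|X\wedge Y|^2$, and let $\|R\|$ be the maximum of $|R(X,Y)|$ over orthonormal pairs.

For a symmetric 2-tensor $q$ on a closed manifold $(M,g)$, define
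$$\mathcal Lq(X,Y)=-\tfrac12\Big[\nabla^2_{X,X}q(Y,Y)+\nabla^2_{Y,Y}q(X,X)-(\nabla^2_{X,Y}+\nabla^2_{Y,X})q(X,Y)\Big].$$
The coordinate formula for the $(0,4)$ curvature tensor gives, for $q$ small in $C^1$,
$$R_{g+q}=R_g+\mathcal Lq+O(\|q\|_{C^1}).\tag{2}$$
The error term vanishes at points where $q=0$ and $\nabla q=0$.

**Lemma 2.** Let $\Sigma\subset M$ be a closed embedded submanifold, and suppose that $q=0$ and $\nabla q=0$ on $\Sigma$. For each $\varepsilon>0$ there is a smooth $\chi:M\to[0,1]$, equal to 1 near $\Sigma$ and supported within distance $\varepsilon$ of $\Sigma$, such that $\tilde g=g+\chi q$ is a metric with the following properties.

(a) We have $\|\tilde g-g\|_{C^1}\le\varepsilon$, and everywhere
$$\|\mathcal L(\chi q)-\chi\mathcal Lq\|\le\varepsilon,\qquad \|R_{\tilde g}-R_g-\chi\mathcal Lq\|\le\varepsilon.$$

(b) Along $\Sigma$, the metrics $g$ and $\tilde g$ have the same 1-jet, and $R_{\tilde g}=R_g+\mathcal Lq$.

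(c) Suppose $g$ is pointwise $\delta$-pinched and $R_g+\mathcal Lq$ is $\delta$-pinched at each point of $\Sigma$. Then $\tilde g$ is pointwise $\delta$-pinched for small $\varepsilon$.

*Proof.* Let $r$ be the distance to $\Sigma$. Near $\Sigma$ we have $|q|\le Cr^2$, $|\nabla q|\le Cr$ and $|\nabla^2r|\le C/r$.

Fix a smooth $\beta:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,-2]$ and to 0 on $[-1,\infty)$. For large $N$ set $\chi=\beta(N^{-1}\log r)$. Then $\chi=1$ for $r\le e^{-2N}$, $\chi=0$ for $r\ge e^{-N}$, and
$$r|\nabla\chi|+r^2|\nabla^2\chi|\le C/N.$$
Hence $\|\chi q\|_{C^1}\le Ce^{-N}$ and $|\nabla^2(\chi q)-\chi\nabla^2q|\le C/N$. Together with (2), this proves (a) and (b).

The function $\min K$ is concave in the curvature tensor, and $\max K$ is convex. So the $\delta$-pinched tensors form an open convex cone. Under the hypotheses of (c), this cone contains the compact family $R_g+\lambda\mathcal Lq$, $0\le\lambda\le1$, along $\Sigma$. Pinching therefore persists at nearby points and under small changes of the tensor and the inner product. By (a), $\tilde g$ is $\delta$-pinched on the support of $\chi$. Elsewhere $\tilde g=g$. ∎

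The change of metric is supported in $\operatorname{supp}q$. We may therefore apply the lemma simultaneously to several pairs $(\Sigma,q)$ whose tensors have disjoint supports.

We will use the following tensors $q$. Along $\Sigma$ write
$$X=x+u,\qquad Y=y+v,$$
with $x,y$ tangent and $u,v$ normal. Then
$$|X\wedge Y|^2=|x\wedge y|^2+|u\wedge v|^2+|x\otimes v-y\otimes u|^2.\tag{3}$$
Let $Q(X,Y;z,z')$ be a smooth multilinear form along $\Sigma$, symmetric in $X,Y$ and symmetric in the normal vectors $z,z'$. At $\exp_p z$ set $q=Q(\cdot,\cdot;z,z)$, using radial parallel transport, and cut $q$ off away from $\Sigma$. Then $q$ and $\nabla q$ vanish on $\Sigma$, and there
$$\mathcal Lq(X,Y)=-Q(X,X;v,v)-Q(Y,Y;u,u)+2Q(X,Y;u,v).\tag{4}$$

For example, let $\Sigma$ be a curve and take
$$Q_1(X,X;z,z)=|x|^2|z|^2+\tfrac13|u\wedge z|^2\ \ge0.\tag{5}$$
The two terms contribute $-|x\otimes v-y\otimes u|^2$ and $-|u\wedge v|^2$ to (4). Since $x\wedge y=0$, we get $\mathcal Lq=-R_1$ on $\Sigma$.

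## 3. Proof of Theorem A

Choose the parameters as follows, and put $s=1-\tau^2$.

| $m$ | $\tau^2$ | $\mu$ | $\tau^2/(4-3\tau^2)$ | $1+\tau^{-2}-2\tau^2$ | $(m+1)\mu$ |
|---|---|---|---|---|---|
| 4 | 3/5 | 3/11 | 3/11 | 22/15 | 15/11 |
| 5 | 7/12 | 9/35 | 7/27 | 65/42 | 54/35 |

In both cases
$$\mu\le\frac{\tau^2}{4-3\tau^2},\qquad 3s\le2(1-\mu),\qquad 1+\tau^{-2}\le m-1,\tag{6}$$
and
$$\lambda:=1+\tau^{-2}-2\tau^2-(m+1)\mu>0.\tag{7}$$
Indeed, $\lambda=17/165$ for $m=4$ and $\lambda=1/210$ for $m=5$. Fix $0<\delta<\mu$.

**Step 1: the background metric.** Let $g$ be the Berger metric on $S^{2m+1}$, obtained from $g_0$ by multiplying lengths along the Hopf fibres by $\tau$. The unit vertical vector at a point $P$ is $\xi=\tau^{-1}iP$. Write $X'$ for the horizontal part of $X$, and $J$ for multiplication by $i$ on horizontal vectors.

The Hopf map is a Riemannian submersion onto $\mathbb{CP}^m$ with holomorphic curvature 4. We use the standard formulas that follow from O'Neill's equations (see also [TU]). For basic horizontal fields $X,Y$, the horizontal part of $\nabla_XY$ is the lift of the Fubini–Study derivative, and
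$$\nabla_\xi\xi=0,\qquad\nabla_\xi X=\nabla_X\xi=\tau JX,\qquad\langle\nabla_XY,\xi\rangle=-\tau\langle JX,Y\rangle.\tag{8}$$
For arbitrary $X,Y$,
$$R_g(X,Y)=\tau^2|X\wedge Y|^2+s|X'\wedge Y'|^2+3s\langle JX',Y'\rangle^2.\tag{9}$$
Thus $\tau^2\le K_g\le4-3\tau^2$, and $g$ is $\delta$-pinched by (6).

**Step 2: the submanifold.** At $e^{i\theta}p$, the tangent and normal spaces of $\Sigma=\Sigma_m$ are
$$T\Sigma=\mathbb R\xi\oplus e^{i\theta}T_pS^m,\qquad N\Sigma=ie^{i\theta}T_pS^m.$$
The induced metric is $\tau^2d\theta^2+g_{S^m}$. The submanifold $\Sigma$ is the preimage of the totally geodesic Lagrangian $\mathbb{RP}^m\subset\mathbb{CP}^m$. By (8), for horizontal tangent vectors $x,y$, its second fundamental form is
$$A(\xi,\xi)=0,\qquad A(x,y)=0,\qquad A(\xi,x)=\tau Jx.$$
So $\Sigma$ is minimal, and every normal vector $\nu$ satisfies
$$|\langle A,\nu\rangle|^2=2\tau^2|\nu|^2.\tag{10}$$

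A normal field has the form $\nu=ie^{i\theta}w(\theta,p)$, where $w(\theta,p)\in T_pS^m\subset\mathbb R^{m+1}$ and
$$w(\theta+\pi,-p)=-w(\theta,p).\tag{11}$$
In horizontal directions the normal connection acts on $w$ as $D$, because $J$ is parallel on $\mathbb{CP}^m$. If $w$ is locally independent of $\theta$, then $\nabla_\xi\nu=\tau J\nu$ is tangent to $\Sigma$. Therefore
$$|\nabla^\perp\nu|^2=\tau^{-2}|\partial_\theta w|^2+|Dw|^2.$$

Decompose $w(\theta,\cdot)=V_{a(\theta)}+w_1(\theta,\cdot)$ with $w_1(\theta,\cdot)\perp\mathcal V$. Since $V_a(-p)=V_a(p)$, condition (11) gives $a(\theta+\pi)=-a(\theta)$. So $a$ has mean zero on $[0,2\pi]$, and Wirtinger's inequality gives $\int|a'|^2\ge\int|a|^2$.

Integrate over the double cover $S^1\times S^m$. The cross terms vanish by (1), and Lemma 1 gives
$$\int\tau^{-2}|\partial_\theta w|^2+|Dw|^2\ \ge\ (1+\tau^{-2})\int|V_{a(\theta)}|^2+(m-1)\int|w_1|^2.$$
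By (6), it follows that
$$\int_\Sigma|\nabla^\perp\nu|^2\ge(1+\tau^{-2})\int_\Sigma|\nu|^2.\tag{12}$$

**Step 3: the new curvature tensor.** Construct $q$ from
$$Q(X,X;z,z)=(\tau^2-\mu)|x|^2|z|^2+s|x'|^2|z|^2+3s\langle Jx',z\rangle^2.$$
By (4), along $\Sigma$,
$$\begin{aligned}-\mathcal Lq(X,Y)={}&(\tau^2-\mu)|x\otimes v-y\otimes u|^2+s|x'\otimes v-y'\otimes u|^2\\&+3s\Big[\langle Jx',v\rangle^2+\langle Jy',u\rangle^2-\langle Jx',u\rangle\langle Jy',v\rangle-\langle Jx',v\rangle\langle Jy',u\rangle\Big].\end{aligned}$$
Expand (9) using (3) and the identity $\langle JX',Y'\rangle=\langle Jx',v\rangle-\langle Jy',u\rangle$. We find that $\tilde R=R_g+\mathcal Lq$ is
$$\begin{aligned}\tilde R(X,Y)={}&\tau^2|x\wedge y|^2+s|x'\wedge y'|^2+|u\wedge v|^2\\&+\mu|x\otimes v-y\otimes u|^2+3s\langle Jx'\wedge Jy',u\wedge v\rangle.\end{aligned}\tag{13}$$

We claim that all sectional curvatures of $\tilde R$ lie in $[\mu,1]$. Given a plane, choose an orthonormal basis $X,Y$ that diagonalizes the quadratic form $X\mapsto|x|^2$. Then $\langle x,y\rangle=\langle u,v\rangle=0$. Put
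$$\alpha=|x\wedge y|,\quad\alpha'=|x'\wedge y'|\le\alpha,\quad\beta=|u\wedge v|,\quad\gamma=|x\otimes v-y\otimes u|.$$
We have $\alpha^2+\beta^2+\gamma^2=1$ and
$$\gamma^2=|x|^2|v|^2+|y|^2|u|^2\ge2\alpha\beta.$$
The last term of (13) has absolute value at most $3s\alpha'\beta$. Using $\mu\le\tau^2$ and $3s\le2(1-\mu)$, we obtain
$$\tilde R(X,Y)-\mu\ \ge\ (1-\mu)(\alpha'^2+\beta^2)-3s\alpha'\beta\ \ge0,$$
$$1-\tilde R(X,Y)\ \ge\ (1-\mu)\gamma^2-3s\alpha\beta\ \ge0.$$
This proves the claim.

Lemma 2 now gives a pointwise $\delta$-pinched metric $\tilde g$ on $S^{2m+1}$. Along $\Sigma$ it has the same 1-jet as $g$ and has curvature $\tilde R$.

**Step 4: stability.** The induced metric, second fundamental form and normal connection of $\Sigma$ are unchanged. So $\Sigma$ is still minimal, and (10) and (12) still hold. By (13), $\tilde R(e,\nu)=\mu|\nu|^2$ for every unit tangent vector $e$. The second variation of volume is therefore
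$$\int_\Sigma|\nabla^\perp\nu|^2-|\langle A,\nu\rangle|^2-\sum_{j=1}^{m+1}\tilde R(e_j,\nu)\ \ge\ \lambda\int_\Sigma|\nu|^2.$$
By (7), $\Sigma$ is strictly stable. ∎

*Remark.* Equality holds for $w=V_{a\cos\theta+b\sin\theta}$. These are exactly the normal parts of the conformal gradient fields of the round $S^{2m+1}$. At $\tau=\mu=1$, formula (7) gives Simons' eigenvalue $-\dim\Sigma$.

## 4. Proof of Theorem B

Let $e_0,\dots,e_n$ be the standard basis of $\mathbb R^{n+1}$, and let $C_i$ be the great circle in the plane of $e_0$ and $e_i$. For odd $n$ we use only $C_1$. For even $n$ we use $C_1$ and $C_2$, which meet at $\pm e_0$.

**Step 1: twisting the normal bundles.** The normal bundle of $C_i$ is the constant space $\{e_0,e_i\}^\perp\cong\mathbb R^{n-1}$. Choose a skew endomorphism $B_i$ of this space as follows. For odd $n$, let $B_1$ be invertible. For even $n$, let $\ker B_1=\mathbb Re_3$ and $\ker B_2=\mathbb Re_4$.

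In Fermi coordinates $(t,z)$ along $C_i$, add to $g_0$ the tensor
$$2\sigma\,b(t)\psi(z)\,\langle B_iz,dz\rangle\,dt.$$
Here $b$ is a bump function of integral 1, and $\psi$ is a cutoff equal to 1 near 0. We take the supports of these tensors to be disjoint, each meeting only its own circle and avoiding $\pm e_0$. Call the resulting metric $g$. Fix $\sigma>0$ so small that $g$ is pointwise $\delta$-pinched, $K_g\le2$, and $\sigma\|B_i\|<2\pi$.

Along $C_i$, the Christoffel symbols satisfy $\Gamma^\bullet_{tt}=0$ and $\Gamma^j_{tk}=\sigma b\,(B_i)_{jk}$. So $C_i$ is a geodesic with normal holonomy $e^{-\sigma B_i}$. Its parallel normal fields are exactly the constant vectors in $\ker B_i$.

For odd $n$, let $\mathcal H$ be the space of $H^1$ normal fields along $C_1$. For even $n$, let $\mathcal H$ be the space of pairs $w=(w_1,w_2)$ of $H^1$ normal fields along $C_1,C_2$ such that
$$\langle w_1(e_0),e_j\rangle=\langle w_2(e_0),e_j\rangle\qquad(j=3,4).$$
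In both cases $\mathcal H$ contains no nonzero parallel element. Since $H^1\subset C^0$ is compact, there is $c>0$ with
$$\sum_i\int_{C_i}|\nabla_tw_i|^2\ge c\,\|w\|_\infty^2\qquad(w\in\mathcal H).$$

**Step 2: lowering the curvature.** Choose smooth functions $a_i:C_i\to[0,1)$ that vanish near $\pm e_0$ and satisfy $\sum_i\int_{C_i}(1-a_i)<c/4$.

On each arc of $C_i\setminus\{\pm e_0\}$, take Fermi coordinates for $g$ based on a parallel frame. Let $g_E$ be the Euclidean metric of these coordinates. It has the same 1-jet as $g$ along the arc, so (2) gives $\mathcal L(g_E-g)=-R_g$ there.

Put $q_i=a_i(t)(g_E-g)$, cut off in tubes so thin that they are disjoint and miss the other circle. Along $C_i$ we have
$$R_g+\mathcal Lq_i=(1-a_i)R_g.$$
This is a positive multiple of $R_g$, so it is $\delta$-pinched. Lemma 2 gives a pointwise $\delta$-pinched metric $\tilde g$ with this curvature and the same 1-jet as $g$ along the circles.

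For $w\in\mathcal H$, the second variation of total length in $\tilde g$ is
$$\sum_i\int_{C_i}|\nabla_tw_i|^2-(1-a_i)R_g(\partial_t,w_i)\ \ge\ \tfrac c2\|w\|^2_\infty.$$
This proves the theorem for odd $n$.

For even $n$, consider the cycle $[C_1]+[C_2]$. The normal parts of any ambient vector field belong to $\mathcal H$. If they are not both zero, the mass has zero first derivative and positive second derivative along the flow. If they are both zero, the flow preserves the cycle. So the cycle is stable. ∎

## 5. Proof of Theorem C

### Part 2: the trace argument

Let $a$ run over an orthonormal basis of $\mathbb R^{n+1}$. In the round metric, (1) gives $\sum_a|D_XV_a|^2=|X|^2$, and we also have $\sum_a|V_a\wedge X|^2=(n-1)|X|^2$. If $\|g-g_0\|_{C^1}\le\eta$ and $K_g\ge\delta$, it follows that
$$\sum_a\Big(|\nabla^g_XV_a|_g^2-R_g(V_a,X)\Big)\le\big(1-(n-1)\delta+O(\eta)\big)|X|_g^2.$$
Let $u$ be a harmonic map with index form $I_u$. Take $X=du(e_i)$, sum over an orthonormal frame of the domain, and integrate:
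$$\sum_aI_u(V_a\circ u)\le\big(1-(n-1)\delta+O(\eta)\big)\int|du|^2.$$
If $\delta>1/(n-1)$ and $\eta$ is small, stability forces $du=0$. ∎

### Part 1: the construction

Volumes, norms and divergences refer to $g_0$ unless indicated otherwise.

A positive definite symmetric contravariant tensor $T$ determines the metric $h=(\det T)^{1/(n-2)}T^{-1}$, which satisfies $h^{-1}dv_h=T\,dv$. The energy of a map $u:(S^n,h)\to(S^n,g)$ is thus
$$\tfrac12\int T^{ij}g(\partial_iu,\partial_ju)\,dv.$$
Put $C=\nabla^g-D$ and $C(T)^k=C^k_{ij}T^{ij}$. The first variation at the identity is $\int T^{ij}(D_iV_j-C^k_{ij}V_k)\,dv$, where $V_j=g_{jk}V^k$. So the identity is harmonic exactly when
$$\operatorname{div}T+C(T)=0.\tag{14}$$
In that case its index form is
$$I(V)=\int T^{ij}\Big[g(\nabla^g_iV,\nabla^g_jV)-\mathrm{Rm}_g(V,\partial_i,\partial_j,V)\Big]dv.\tag{15}$$

We will concentrate $T$ on many thin tubes in which $g$ has low curvature.

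**Step 1: parameters.** Fix $\kappa>0$ with $\delta<\kappa<1/(n-1)$. Then fix a small $\varepsilon\in(0,\kappa/2)$ with
$$(n-1)(\kappa+2\varepsilon)<1,\qquad\frac{\kappa-2\varepsilon}{1+2\varepsilon}>\delta,\qquad\frac{\kappa-2\varepsilon}{\kappa+2\varepsilon}>\delta'.\tag{16}$$

Let $G$ be the group of coordinate sign changes of $\mathbb R^{n+1}$, and let $\Omega\subset S^n$ be an open orthant. Choose $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta<1$, and extend it $G$-invariantly. Hölder's inequality, Sobolev's inequality and Lemma 1 give
$$\int(1-\zeta^2)|V|^2\le c_n\|1-\zeta^2\|_{L^{n/2}}\int|DV|^2.$$
The norm on the right can be made arbitrarily small. By Lemma 1 and (16), we can therefore fix $\zeta$ so that
$$\int|DV|^2>(n-1)\int(\kappa+2\varepsilon+1-\zeta^2)|V|^2\qquad\text{for all }0\ne V\in H^1.\tag{17}$$

**Step 2: a periodic pattern.** In the flat torus $\mathbb R^n/\mathbb Z^n$, consider the circles
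$$L_i=\{y:\ y_j=i/(n+1)\text{ for all }j\ne i\},\qquad i=1,\dots,n.$$
They are pairwise disjoint because $n\ge3$. Near each one, define $q$ by (5). Its coefficients are quadratic polynomials, so $\mathcal Lq=-R_1$ on a whole neighbourhood of the circles.

Lemma 2(a) gives a periodic function $\chi$ with values in $[0,1]$, equal to 1 near the circles, and a periodic tensor $H=\chi q$ with
$$\|\mathcal LH+\chi R_1\|\le\varepsilon.$$
Choose smooth periodic functions $\rho_i\ge0$ of mean 1, with $\rho_i$ independent of $y_i$ and supported in $\{\chi=1\}$.

Use stereographic coordinates $x$ on $\Omega$, so that $g_0=f|dx|^2$ and the frame $E_i=f^{-1/2}\partial_i$ is orthonormal. For small $\ell>0$ set
$$g_\ell=g_0+(1-\kappa)\,\ell^2\zeta f^2\,H_{jk}(x/\ell)\,dx^jdx^k,$$
$$T_\ell=\sum_i\big(1-\zeta+\zeta\rho_i(x/\ell)\big)E_i\otimes E_i.$$
Extend both $G$-invariantly. They are smooth on $S^n$, since they equal $g_0$ and $g_0^{-1}$ near the walls of the orthants.

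We have $\|g_\ell-g_0\|_{C^1}=O(\ell)$. By (2),
$$\|R_{g_\ell}-k_\ell R_1\|\le\varepsilon+O(\ell),\qquad k_\ell=1-(1-\kappa)\zeta\,\chi(x/\ell)\in[\kappa,1].\tag{18}$$
By (16), for small $\ell$ the metric $(1+2\varepsilon)g_\ell$ has both required pinching properties. It is as $C^1$-close to $g_0$ as we wish, if $\varepsilon$ and then $\ell$ are small. Scaling the target affects neither harmonicity nor stability, so we work with $g_\ell$.

The tensors $T_\ell$ are uniformly bounded and uniformly positive definite. They converge weak-* in $L^\infty$ to $g_0^{-1}$ as $\ell\to0$. Since $\partial_i\rho_i=0$ for each $i$, the fields $\operatorname{div}T_\ell$ are uniformly bounded. Hence they converge weak-* to zero.

**Step 3: making the identity harmonic.** For a vector field $W$, put $(SW)^{ij}=D^iW^j+D^jW^i$ and $PW=\operatorname{div}SW$. The operator $P$ is elliptic and self-adjoint, and its kernel consists of the Killing fields.

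No nonzero Killing field is $G$-invariant, because a skew matrix commuting with $G$ vanishes. So, for fixed $p>n$, the map $P:W^{2,p}\to L^p$ is an isomorphism on $G$-invariant fields.

The tensor $C_\ell=\nabla^{g_\ell}-D$ is $G$-invariant and $O(\ell)$. Hence for small $\ell$ we can solve
$$PW_\ell+C_\ell(SW_\ell)=-\operatorname{div}T_\ell-C_\ell(T_\ell)$$
with $W_\ell$ invariant and bounded in $W^{2,p}$. By elliptic regularity, $W_\ell$ is smooth. The equation shows that $PW_\ell\rightharpoonup0$ in $L^p$. So $W_\ell\rightharpoonup0$ in $W^{2,p}$, and $W_\ell\to0$ in $C^1$ by compact embedding.

Put $\hat T_\ell=T_\ell+SW_\ell$. Then $\hat T_\ell-T_\ell\to0$ uniformly, so $\hat T_\ell$ is uniformly positive definite. It satisfies (14) for $g_\ell$. In particular, $\operatorname{div}\hat T_\ell\to0$ uniformly. If $h_\ell$ is the metric associated with $\hat T_\ell$, then $\mathrm{id}:(S^n,h_\ell)\to(S^n,g_\ell)$ is harmonic.

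**Step 4: strict stability.** Suppose that along some sequence $\ell\to0$ there are fields $V_\ell$ with $\|V_\ell\|_{L^2}=1$ and $I_\ell(V_\ell)\le0$. By (15) and (18), they are bounded in $H^1$. Pass to a subsequence converging weakly in $H^1$ and strongly in $L^2$ to some $V\ne0$.

In the gradient term of (15), replacing $g_\ell$ and $\nabla^{g_\ell}$ by $g_0$ and $D$ causes an error $o(1)$. For a fixed smooth field $U$, integration by parts gives
$$\int\hat T_\ell^{ij}\langle D_iV_\ell,D_jU\rangle=-\int\big\langle V_\ell,\ (\operatorname{div}\hat T_\ell)^jD_jU+\hat T_\ell^{ij}D^2_{ij}U\big\rangle\ \longrightarrow\ \int\langle DV,DU\rangle.$$
Expanding the inequality $\int\hat T_\ell^{ij}\langle D_i(V_\ell-U),D_j(V_\ell-U)\rangle\ge0$, we get
$$\liminf\int\hat T_\ell^{ij}\langle D_iV_\ell,D_jV_\ell\rangle\ge2\int\langle DV,DU\rangle-\int|DU|^2.$$
Letting $U\to V$ in $H^1$ shows that this lower limit is at least $\int|DV|^2$.

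In the curvature term, replacing $\hat T_\ell$ by $T_\ell$ causes an error $o(1)$. We have $k_\ell\le1$ everywhere, and $k_\ell=1-(1-\kappa)\zeta$ wherever $\rho_i(x/\ell)\ne0$. By (18), on each orthant the quantity $T_\ell^{ij}\mathrm{Rm}_{g_\ell}(V_\ell,\partial_i,\partial_j,V_\ell)$ is at most
$$\sum_i\Big[(1-\zeta)(1+2\varepsilon)+\zeta\rho_i(x/\ell)\big(1-(1-\kappa)\zeta+2\varepsilon\big)\Big]|V_\ell\wedge E_i|^2.$$
Now $\rho_i(x/\ell)\to1$ weak-*, and $V_\ell\to V$ in $L^2$. So the integral of this expression over the sphere tends to
$$(n-1)\int\big(\kappa\zeta^2+1-\zeta^2+2\varepsilon\big)|V|^2.$$
By (17), $\liminf I_\ell(V_\ell)>0$, a contradiction. Hence the identity is strictly stable for all small $\ell$. ∎

## 6. Proof of Theorem D

Since $\frac32\tan\frac\pi8<0.622<0.636<\frac2\pi$, for $n=3,4$ we can fix $\omega\in(\frac12,1)$ with
$$(n-1)\,\omega\tan\frac{\pi\omega}4<\frac2\pi.\tag{19}$$

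Let $\Gamma\subset S^n$ be the union of the coordinate great circles. It is a graph with $2(n+1)$ vertices $\pm e_i$, each of degree $2n$, and $2n(n+1)$ edges of length $\pi/2$.

**Step 1: the metric.** Let $a:\Gamma\to[0,1-\omega^2]$ be smooth, zero near the vertices, and $L^1$-close to $1-\omega^2$. The required closeness is fixed in Step 2.

Apply Lemma 2 to the tensors obtained from $aQ_1$ in (5), cut off in disjoint tubes. We get a metric $g\ge g_0$ with the same 1-jet as $g_0$ along $\Gamma$, and with curvature $(1-a)R_1$ there. Its sectional curvatures can be placed in an arbitrarily small neighbourhood of $[\omega^2,1]$. Since $\omega^2>1/4$, we may take $g$ globally 1/4-pinched.

**Step 2: the graph is a strict local minimum.** For a family $x=(x_v)$ of points of $S^n$ indexed by the vertices, put
$$F(x)=\sum_{\text{edges }vw}d_g(x_v,x_w)^2.$$
Let $x^0$ be the family $x^0_v=v$.

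Each edge is the unique minimizing $g$-geodesic between its endpoints, because $g\ge g_0$ with equality along the edge. It has no conjugate points, because $K\le1$ along it. So $F$ is smooth near $x^0$. The edges leave each vertex in opposite pairs, so $x^0$ is a critical point.

The Hessian of $F$ at $x^0$, in a direction $V=(V(v))$, is $\pi\mathcal I_a(V)$, where
$$\mathcal I_a(V)=\sum_{\text{edges}}\int_0^{\pi/2}|Z'|^2-(1-a)|Z^\perp|^2.$$
Here $Z$ is the Jacobi field on the edge with end values given by $V$.

We first evaluate this form for $a\equiv1-\omega^2$. Write
$$V(\pm e_i)=\sum_{j\ne i}(s_{ij}\pm t_{ij})e_j,$$
and consider the four edges from $\sigma e_i$ to $\sigma'e_j$, with $\sigma,\sigma'=\pm1$.

The tangential part of $Z$ is linear. Its end values differ by $\sigma's_{ij}+\sigma s_{ji}+\sigma\sigma'(t_{ij}+t_{ji})$. So the four edges contribute
$$\frac8\pi\Big(s_{ij}^2+s_{ji}^2+(t_{ij}+t_{ji})^2\Big).$$

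For $l\ne i,j$, the vector $e_l$ is a parallel normal field on these edges. Put $\phi=\pi\omega/2$. A normal component with end values $\alpha,\beta$ contributes
$$\frac{\omega}{\sin\phi}\big[(\alpha^2+\beta^2)\cos\phi-2\alpha\beta\big].$$
Take $\alpha=s_{il}+\sigma t_{il}$ and $\beta=s_{jl}+\sigma't_{jl}$, sum over the signs, and use $2s_{il}s_{jl}\le s_{il}^2+s_{jl}^2$. The result is at least
$$-4\omega\tan(\phi/2)\,(s_{il}^2+s_{jl}^2)+4\omega\cot\phi\,(t_{il}^2+t_{jl}^2).$$

Each ordered pair $(i,l)$ occurs for $n-1$ values of $j$. Hence
$$\mathcal I_{1-\omega^2}(V)\ge4\sum_{i\ne j}\Big[\Big(\frac2\pi-(n-1)\omega\tan\frac{\pi\omega}4\Big)s_{ij}^2+(n-1)\omega\cot\phi\;t_{ij}^2\Big].$$
By (19), this is positive definite.

Solutions of the Jacobi equation depend continuously on $a\in L^1$, and so does the finite-dimensional form $\mathcal I_a$. We choose $a$ in Step 1 so that $\mathcal I_a$ is positive definite. Then there is $r\in(0,\frac12)$ such that $x^0$ is the unique minimizer of $F$ on $\{x:|x_v-v|\le2r\text{ for all }v\}$.

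**Step 3: thickening the graph.** For each vertex $v$, take a two-sphere with $2n$ discs removed, and call it $S_v$. Fix a metric on it that is a product near the boundary, with boundary circles of length 1. Join these pieces according to $\Gamma$ by flat cylinders $[0,\Lambda]\times\mathbb R/\mathbb Z$, respecting orientations. This gives a closed surface $N_\Lambda$ of genus
$$2n(n+1)-2(n+1)+1=2n^2-1.$$

For $u\in H^1(N_\Lambda,S^n)$, let $\bar u_v\in\mathbb R^{n+1}$ be the mean of $u$ over $S_v$. Minimize the energy $E(u)$, with target metric $g$, subject to $|\bar u_v-v|\le r$ for all $v$. The constraint is weakly closed, so a minimizer $u$ exists.

Compare $u$ with the map that equals $v$ on $S_v$ and traverses the edges at constant speed on the cylinders. This gives
$$2\Lambda E(u)\le F(x^0).$$
Put $x_v=\bar u_v/|\bar u_v|$, so that $|x_v-v|\le2r$. The Poincaré and trace inequalities on the fixed pieces $S_v$ give
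$$|x_v-\bar u_v|+\|u-x_v\|_{L^2(\partial S_v)}\le C\Lambda^{-1/2}.$$
On the cylinder of an edge $vw$, the Cauchy–Schwarz inequality gives
$$2\Lambda E(u|_{\rm cylinder})\ge\int_0^1d_g\big(u(0,\theta),u(\Lambda,\theta)\big)^2d\theta\ge d_g(x_v,x_w)^2-C\Lambda^{-1/2}.$$
Summing over the edges, $F(x)\le F(x^0)+C\Lambda^{-1/2}$. By Step 2, $x\to x^0$ as $\Lambda\to\infty$, and so $\bar u_v\to v$.

For large $\Lambda$ the constraints are therefore strict, and $u$ minimizes energy among all maps sufficiently $L^2$-close to it. In particular, it minimizes energy on every small disc with its own boundary values. By Morrey's theorem [Mo], such a map from a surface into a closed Riemannian manifold is smooth and harmonic.

The map $u$ is stable because it is a local minimizer. It is nonconstant because the means $\bar u_v$ are distinct. Rescaling $g$ gives $1/4<K\le1$. ∎
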